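# Exact time evolution of the autocorrelation function and convergence of dynamical replica theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Glauber dynamics of the Sherrington–Kirkpatrick (SK) model is studied for a fixed sample and an arbitrary initial configuration. It is proved that closed dynamical equations of Thouless–Anderson–Palmer type give the local magnetizations, the energy and the autocorrelation function exactly as $N\to\infty$. They hold at every positive temperature, on any finite time window, and for all $2^N$ initial configurations at once. They therefore apply after any waiting time, also in the spin-glass phase. Iterating the equations defines a hierarchy of order parameters that begins with the joint spin–field distribution. It is proved that dynamical replica theory based on the $k$-th member has error at most $K^k/\sqrt{k!}$. Replica symmetry is not assumed.

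## 1. Introduction

The free energy landscape of a spin glass contains many metastable states. In the Sherrington–Kirkpatrick (SK) model they are described, sample by sample, by the Thouless–Anderson–Palmer (TAP) equations [1]. A system that has aged for a waiting time $t_w$ is correlated with its couplings in a way that is not known explicitly. This is the main obstacle to computing the autocorrelation function $c(t_w+t,t_w)$.

Dynamical mean-field theory [2] avoids the obstacle by following the whole history from a simple initial ensemble. For initial states independent of the couplings, rigorous results exist for Langevin dynamics [3], for Glauber dynamics at the level of path large deviations [4], and for block-sequential updates [5]. Szamel [6] recently derived closed equations for equilibrium Glauber dynamics at and above the critical temperature. For spherical models, Dembo and Subag [7] treated particular initial ensembles that depend on the disorder. To my knowledge, no exact description has been proved for an arbitrary aged configuration.

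Dynamical replica theory (DRT) instead uses macroscopic quantities of the present state. It closes their equations by assuming equipartitioning within each subshell on which they are constant. The quantities first used were the magnetization and energy [8], followed by the joint spin–field distribution [9]. DRT is exact if the chosen quantities obey closed equations of their own [10], but equipartitioning itself already fails in a high-temperature expansion [11]. MacLaurin [12] gave an autonomous flow for the spin–field distribution, which according to [5] appears to be valid only at high temperature.

Sakata [13] extended DRT to the autocorrelation function under replica symmetry. The resulting equations describe it well in the paramagnetic and ferromagnetic phases. In the spin-glass phase they depart from simulations, increasingly so as $t_w$ grows. Higher-order macroscopic quantities were suggested there as a remedy, but it has remained open which quantities suffice and whether such refinements converge.

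In this paper I prove two results. Theorem 1 gives exact closed equations that hold from every configuration simultaneously. Theorem 2 gives an explicit hierarchy of subshells for which DRT converges faster than exponentially, in every phase. The form of the closed equations is not new: they are the asynchronous counterpart of dynamical TAP equations obtained by Plefka-type expansions [14–17]. The new points are their proof, their uniformity in the initial state, and the convergence of DRT.

Section 2 fixes the model. Section 3 states and proves the closed equations, and section 4 applies them to DRT. Section 5 discusses the scope of the results. Two technical proofs are given in the appendices.

## 2. Model setup

The Hamiltonian of $N$ Ising spins is
$$
\mathcal H(\sigma)=-\sum_{i<j}J_{ij}\sigma_i\sigma_j-h\sum_i\sigma_i,\qquad J_{ij}=\frac{J_0}{N}+JW_{ij}.
$$
Here $W$ is symmetric with zero diagonal, and its entries above the diagonal are independent centred Gaussians of variance $1/N$. Put $g=\beta J\in(0,\infty)$, and let $A=(\beta J_{ij})$, with zero diagonal.

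Each site has a Poisson clock of rate one. When it rings, the spin becomes $\operatorname{sgn}(H_i+U)$. The threshold $U$ is drawn afresh with density $\psi(U)=\frac12\operatorname{sech}^2U$, and
$$
H(t)=A\sigma(t^-)+b(t).\tag{1}
$$
The flip rates are then $w_i=\frac12(1-\sigma_i\tanh H_i)$. The choice $b=\beta h\mathbf 1$ is the dynamics of [13], but time-dependent fields will also be needed.

Write $\operatorname{Av}=N^{-1}\sum_i$, $\langle v,v'\rangle=\operatorname{Av}v_iv_i'$ and $\|v\|^2=\langle v,v\rangle$. The Euclidean norm is $|v|=\sqrt N\|v\|$. The magnetization, randomness energy and autocorrelation function are
$$
m(t)=\langle\mathbf 1,\sigma(t)\rangle,\quad r(t)=\tfrac J2\langle\sigma(t),W\sigma(t)\rangle,\quad c(t,u)=\langle\sigma(t),\sigma(u)\rangle.\tag{2}
$$
The symbol $\mathbb E$ denotes the average over the dynamics at fixed couplings and fixed initial configuration.

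All times lie in a fixed window $[0,t_*]$. A path $b$ is *regular* if $\|b(t)\|\le L$ and $\|b(t)-b(u)\|\le L|t-u|$, for a fixed but arbitrary $L$. Constants $K$ depend only on $\beta,J,J_0,h,t_*,L$ and may change from line to line. I work on the event $\|W\|_{\rm op}\le3$, whose complement has exponentially small probability.

## 3. Time evolution of macroscopic quantities

### 3.1. Closed equations for one sample

Consider a single spin $S(t)$, updated by the same rule in the field
$$
H(t)=a(t)+g\eta(t)+g^2\int_0^tR(t,u)\,[S(u)-x(u)]\,du.\tag{3}
$$
Here $\eta$ is an independent centred Gaussian process with covariance $C$. The *input* is $y=(a,x,C,R)$. It is always measurable, with $a$ bounded, $|x|\le1$, $|R|\le1$, and $C$ positive semidefinite with $|C|\le4$. Such inputs form a convex set.

The outputs are
$$
\mu(t)=\mathbb ES(t),\quad \Gamma(t,u)=\mathbb ES(t)S(u),\quad \chi(t,u)=\mathbb E^u[2S(t)\tanh U_u].\tag{4}
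$$
Under $\mathbb E^u$ an extra ring, with threshold $U_u$, is placed at time $u<t$. Since $-\psi'/\psi=2\tanh$, the function $\chi$ is the response $\delta\mu(t)/\delta a(u)$, and $|\chi|\le\int|\psi'|=1$. The spin changes only at rings, so all three outputs are 2-Lipschitz in $t$.

Take one such spin for each site, with $S_i(0)=\sigma_i$ and input $y_i=(a_i,x_i,C,R)$. For given $\sigma$ and $a$, the *centred system* for $(x,C,R)$ is
$$
x_i(t)=\mu_i(t),\quad C(t,u)=\operatorname{Av}[\Gamma_i(t,u)-\mu_i(t)\mu_i(u)],\quad R(t,u)=\operatorname{Av}\chi_i(t,u).\tag{5}
$$
The *dynamical TAP equations* are (5) together with
$$
a(t)=Ax(t)+b(t).\tag{6}
$$
The term $-g^2\int Rx$ in (3) is the retarded Onsager reaction.

**Theorem 1.** *Equations (5) and (6) have a unique solution. There is $c_0>0$ such that, for every $\varepsilon>0$ and all large $N$, the following holds with probability at least $1-e^{-c_0N}$ over the couplings. For all initial configurations $\sigma$, all regular $b$ and all $u\le t\le t_*$,*
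$$
\|\mathbb E\sigma(t)-x(t)\|\le\varepsilon,
$$
*and the following relations hold with mean absolute error at most $\varepsilon$:*
$$
\begin{aligned}
m(t)&\simeq\langle\mathbf 1,x(t)\rangle,\\
r(t)&\simeq\tfrac J2\langle x(t),Wx(t)\rangle+\beta J^2\int_0^tR(t,v)C(t,v)\,dv,\\
c(t,u)&\simeq\langle x(t),x(u)\rangle+C(t,u).
\end{aligned}\tag{7}
$$

One event covers all $\sigma$. By the Markov property, $\sigma$ may thus be the configuration reached after any history, including a waiting time that grows with $N$. Because $C(t,0)=0$, the autocorrelation $c(t_w+t,t_w)$ is then $\langle\sigma,x(t)\rangle$.

### 3.2. Stability of the closed equations

Regard an input as a function $y(\alpha)$ of an index $\alpha$, which runs over the symbols $a(t)$, $x(t)$, $C(t,u)$ and $R(t,u)$. Indices of the last three kinds are denoted by $\omega$, with $u\le t$. Let $F_\omega(\sigma_i,y_i)$ be the corresponding single-site quantity in (5), namely $\mu_i$, $\Gamma_i-\mu_i\mu_i$ or $\chi_i$.

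Let $\pi$ be Lebesgue measure on $[0,t]$, with a unit mass added at $u$ when $\omega=R(t,u)$. For a variation $\Delta$ of the input, define
$$
|\Delta|_\omega^2=\int\pi(dv)\Big\{\Delta a(v)^2+\Delta C(v,v)^2+\int\pi(dv')\Delta C(v,v')^2+\int_0^v\big[\Delta R(v,v')^2+\Delta x(v')^2\big]dv'\Big\}.\tag{8}
$$
Thus $|\cdot|_\omega$ is the $L^2$ norm of a measure $\nu_\omega$ on indices, of mass at most $K$.

**Lemma 1.** *Along a segment of inputs $y+\theta\Delta$,*
$$
\frac{d}{d\theta}F_\omega(\sigma_i,y+\theta\Delta)=\int\varphi(\alpha;\sigma_i,y+\theta\Delta)\,\Delta(\alpha)\,\nu_\omega(d\alpha),
$$
*where $|\varphi|\le K$ and $|\varphi(\cdot;\sigma_i,y)-\varphi(\cdot;\sigma_i,y')|_\omega\le K|y-y'|_\omega$. The same holds for $\Gamma(t,u)$.*

The proof is in appendix A. The next lemma expresses causality.

**Lemma 2.** *Let $E\ge0$ be a bounded measurable function of the index, with $E(\omega)^2\le K(\varepsilon^2+|E|_\omega^2)$ for all $\omega$. Then*
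$$
E(x(t))^2\le K\Big(\varepsilon^2+\int_0^tE(a(u))^2du\Big),\qquad \sup_\omega E(\omega)\le K\Big(\varepsilon+\sup_uE(a(u))\Big).
$$

*Proof.* Put $Q(t)=|E|^2_{x(t)}$, which is nondecreasing. By (8), $\int_0^t|E|^2_{R(t,u)}du\le KQ(t)$. Hence $E(x(t))^2$, $E(C(t,u))^2$ and $\int_0^tE(R(t,u))^2du$ are all at most $K(\varepsilon^2+Q(t))$. Differentiating (8) gives
$$
Q'(t)\le E(a(t))^2+K(\varepsilon^2+Q(t)).
$$
Gronwall's inequality proves the claims for $x$ and $C$. Inserting these bounds in $|E|_{R(t,u)}$ proves the claim for $R$. ∎

Compare two solutions of (5), with data $(\sigma,a)$ and $(\sigma+\Delta\sigma,a+\Delta a)$. Allow residuals of size $\varepsilon$, measured in $\|\cdot\|$ for $x$ and pointwise for the kernels. Take $E(\alpha)=\|\Delta y(\alpha)\|$, where a kernel counts as a vector with $N$ equal entries. Squaring the bound of Lemma 1 and averaging over sites verifies the hypothesis of Lemma 2. Therefore
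$$
\begin{aligned}
\|\Delta x(t)\|^2&\le K\Big(\varepsilon^2+\|\Delta\sigma\|^2+\int_0^t\|\Delta a(u)\|^2du\Big),\\
|\Delta C|+|\Delta R|&\le K\Big(\varepsilon+\|\Delta\sigma\|+\sup_u\|\Delta a(u)\|\Big).
\end{aligned}\tag{9}
$$

For successive iterates of (5) at fixed $a$, the same proof gives $Q_{n+1}(t)\le K\int_0^tQ_n$. So (5) has a solution, which is unique by (9). By (9) again, iteration of $a\mapsto Ax+b$ converges to the unique solution of (5) and (6).

### 3.3. Stability of the microscopic dynamics

Let $D_jf=\frac12(f|_{\sigma_j=1}-f|_{\sigma_j=-1})$ and $\lambda(f)=\max_\sigma|Df(\sigma)|$. The following estimate is of Bakry–Émery type [18].

**Lemma 3.** *Let $B$ be symmetric with zero diagonal and $\|B\|_{\rm op}\le K$. Let $P_{u,t}$ be the propagator for the field $B\sigma+b(t)$, where $b$ is any continuous path.*

*(i) $\lambda(P_{u,t}f)\le K\lambda(f)$.*

*(ii) From any fixed configuration, $\operatorname{Var}f(\sigma(t))\le Kt\lambda(f)^2$.*

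*(iii) Adding a non-anticipating random field $e(u)$ changes $\mathbb Ef(\sigma(t))$ by at most $K\lambda(f)\int_0^t\mathbb E|\bar e(u)|\,du$, where $\bar e_i=\min(|e_i|,2)$.*

*(iv) Parts (ii) and (iii) also hold for $c(t,u)$, with $N^{-1/2}$ in place of $\lambda(f)$.*

*Proof.* With $\theta_k=\tanh H_k$, the generator is $\mathcal Lf=\sum_k(\theta_k-\sigma_k)D_kf$. Put $G_j=D_jP_{u,t}f$. The backward equation and the discrete product rule give
$$
(\partial_u+\mathcal L)G_j=G_j-\sum_k(D_j\theta_k)(G_k-2\sigma_jD_kG_j).
$$
Also $\mathcal L(G_j^2)-2G_j\mathcal LG_j=4\sum_kw_k(D_kG_j)^2$. Completing the square in $D_kG_j$ yields
$$
(\partial_u+\mathcal L)|G|^2\ge-2\sum_{j,k}G_j(D_j\theta_k)G_k-\sum_jG_j^2\sum_k\frac{(D_j\theta_k)^2}{w_k}.
$$

By the mean value theorem, $D_j\theta_k=B_{kj}\operatorname{sech}^2H'$ with $|H'-H_k|\le2|B_{kj}|$. This has two consequences.

- We have $D_j\theta_k=B_{kj}\operatorname{sech}^2H_k+O(B_{kj}^2)$. The row and column sums of $(B_{kj}^2)$ are at most $K$, so the matrix $(D_j\theta_k)$ has operator norm at most $K$.
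- We have $\operatorname{sech}^2H'\le K\operatorname{sech}^2H_k\le4Kw_k$, so $\sum_k(D_j\theta_k)^2/w_k\le K$.

Thus $(\partial_u+\mathcal L)|G|^2\ge-K|G|^2$, and $e^{Ku}|G|^2$ is a submartingale along the dynamics. This proves (i).

The martingale $P_{u,t}f(\sigma(u))$ accumulates variance at rate $4\sum_kw_kG_k^2$, which gives (ii). Under the perturbed dynamics it acquires the drift $\sum_k[\tanh(H_k+e_k)-\tanh H_k]G_k$, which gives (iii).

For (iv), first condition on the past up to time $u$ and apply (ii) or (iii) to the linear function $\langle\sigma(u),\cdot\rangle$. What remains is $f(\sigma)=\langle\sigma,P_{u,t}\sigma\rangle$, evaluated at time $u$. Flipping one spin in the first factor changes $f$ by $O(1/N)$, and the second factor is controlled by (i). So $\lambda(f)\le KN^{-1/2}$, and (ii) or (iii) applies again. ∎

### 3.4. Replacement of the couplings

A *datum* is a triple $(\sigma,a,x)$ in which $a$ is regular and each $x_i$ is 2-Lipschitz with values in $[-1,1]$. With $x$ prescribed, determine the kernels from
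$$
C(t,u)=\operatorname{Av}\mathbb E\big[(S_i(t)-x_i(t))(S_i(u)-x_i(u))\big],\qquad R=\operatorname{Av}\chi_i.\tag{10}
$$
Existence, uniqueness and stability under residuals follow as in section 3.2, with $\Delta x=0$.

**Lemma 4.** *Fix a datum, a vector $v\in[-2,2]^N$ and times $u\le t$. Let $W'$ have the law of $W$, and run the dynamics from $\sigma$ in the field $a(t)+gW'(\sigma(t^-)-x(t))$. Then the three differences*
$$
\mathbb E\langle v,\sigma(t)\rangle-\langle v,\mu(t)\rangle,\qquad \mathbb Ec(t,u)-\operatorname{Av}\Gamma_i(t,u),
$$
$$
\mathbb E\big\langle\sigma(t)-x(t),W'(\sigma(t)-x(t))\big\rangle-2g\int_0^tR(t,u')C(t,u')\,du'
$$
*tend to zero in probability over $W'$, uniformly in the fixed choices. Here $\mu,\Gamma,C,R$ come from (10).*

This is ordinary dynamical mean-field theory, since the datum does not depend on the couplings. Appendix B proves it in the form needed here.

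The data of interest do depend on the couplings. The idea is that a small change of the coupling matrix removes this dependence, and that such a change has no macroscopic effect when it acts only on thermal fluctuations.

*Proof of Theorem 1.* Enlarge $L$ so that $Ax+b$ is regular for all the paths $x$ and $b$ under consideration.

*Step 1: $W$ is close to a typical matrix for every datum.* Choose a set $\mathcal N$ of data such that every datum lies within $\varepsilon$ of a member with the same $\sigma$, in the distance $\sup_t(\|\Delta a\|+\|\Delta x\|)$. Sampling at $O(1/\varepsilon)$ times and covering Euclidean balls gives $|\mathcal N|\le e^{K_\varepsilon N}$.

For $d\in\mathcal N$, let $\mathcal G_d$ be the set of $W'$ with $\|W'\|_{\rm op}\le3$ for which the differences in Lemma 4 are at most $\varepsilon$ in absolute value. This is required at all times in $\varepsilon\mathbb Z\cap[0,t_*]$, with $v=x(t)-\mu(t)$. For large $N$, every $\mathcal G_d$ has probability at least $1/2$. Gaussian isoperimetry [19], in the Hilbert–Schmidt distance, gives
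$$
\Pr\big[\operatorname{dist}_{\rm HS}(W,\mathcal G_d)\ge N^{1/4}\big]\le e^{-N^{3/2}/4}.
$$
By a union bound, $W$ is within $N^{1/4}$ of all the sets $\mathcal G_d$, outside an event of superexponentially small probability. Fix such a $W$.

*Step 2: replacement.* Take any $\sigma$ and any regular $b$. Let $\bar\sigma(t)=\mathbb E\sigma(t)$ be the true mean, whose coordinates are 2-Lipschitz. Choose $d=(\sigma,a',x')\in\mathcal N$ within $\varepsilon$ of $(\sigma,A\bar\sigma+b,\bar\sigma)$. Choose $W'\in\mathcal G_d$ with $\|W-W'\|_{\rm HS}\le N^{1/4}$.

The true field (1) equals $a'+gW'(\sigma-x')+e$, where
$$
e=(A\bar\sigma+b-a')+gW'(x'-\bar\sigma)+(A-gW')(\sigma-\bar\sigma).
$$
Applying Lemma 3(ii) to each row of $A-gW'$ gives
$$
\mathbb E\|(A-gW')(\sigma-\bar\sigma)\|^2\le\frac KN\|A-gW'\|_{\rm HS}^2\le KN^{-1/2}.\tag{11}
$$
Hence $\mathbb E\|e\|\le K\varepsilon$ for large $N$. The single-time observables in Lemma 4 have $\lambda\le KN^{-1/2}$. By Lemma 3(iii) and (iv), all three differences remain $O(\varepsilon)$ at grid times when $\mathbb E$ refers to the true dynamics.

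*Step 3: closure.* Let primes denote the solution of (10) for $d$. The first difference, with $v=x'(t)-\mu'(t)$, gives
$$
\|x'(t)-\mu'(t)\|^2=\langle v,x'(t)-\bar\sigma(t)\rangle+\langle v,\bar\sigma(t)-\mu'(t)\rangle\le K\varepsilon.
$$
This extends to all $t$ by Lipschitz continuity. So $(a',x',C',R')$ satisfies (5) and (6) with residual $K\sqrt\varepsilon$. By (9) and Gronwall's inequality, it is within $K\sqrt\varepsilon$ of the exact solution. This proves the claims for $\bar\sigma$, $\mathbb Em$ and $\mathbb Ec$ at grid times.

For the energy, write
$$
\mathbb E\langle\sigma,W\sigma\rangle=\langle\bar\sigma,W\bar\sigma\rangle+\mathbb E\langle\sigma-\bar\sigma,W(\sigma-\bar\sigma)\rangle.
$$
In the last term, replacing $W$ by $W'$ costs $KN^{-1/4}$, as in (11). Replacing $\bar\sigma$ by $x'$ then costs $K\varepsilon$. The third difference now gives (7) for $\mathbb Er$.

All these expectations are Lipschitz in time, so the restriction to the grid can be removed. The variances of $m,r,c$ are at most $K/N$ by Lemma 3. Since $\varepsilon$ was arbitrary, the theorem follows. ∎

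From now on let $\varepsilon$ tend to zero slowly with $N$, and work on the event of Theorem 1. Error terms $o(1)$ are uniform in configurations and times.

## 4. Results for dynamical replica theory

### 4.1. Hierarchy of subshells

Take $b=\beta h\mathbf 1$. For a configuration $\sigma$, set $x^0(t)=\sigma$ and define
$$
a^k=Ax^{k-1}+\beta h\mathbf 1,\qquad (x^k,C^k,R^k)=\text{the solution of (5) for }(\sigma,a^k).\tag{12}
$$
Write $y^k[\sigma]=(a^k,x^k,C^k,R^k)$. The field $a^k$ is built from $k$ nested multiplications by the coupling matrix, with single-site calculations in between.

Let $s$ denote the configuration recorded at the waiting time. The order parameter of depth $k$ is the empirical distribution
$$
\mathcal D_k(s,\sigma)=\frac1N\sum_i\delta_{(s_i,\,\sigma_i,\,a_i^1,\ldots,a_i^k)}.\tag{13}
$$
Since $a^1$ is the local field, $\mathcal D_1$ is the spin–field distribution of [9] with the label $s_i$ added. It determines the three dynamical variables $m,r,c$ of [13].

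Two pairs $(s,\sigma)$ and $(\hat s,\hat\sigma)$ lie in the same *subshell of depth $k$ and width $\zeta$* if their lists in (13) can be matched by a permutation of the sites so that
$$
\|\Delta s\|+\|\Delta\sigma\|+\max_{j\le k}\sup_t\|\Delta a^j(t)\|\le\zeta.
$$

I formulate equipartitioning by repeated coarse graining, in the manner of the Ehrenfests. The *DRT process* follows Glauber dynamics, with $s$ kept equal to $\sigma$ up to time $t_w$. At the times $\rho,2\rho,\ldots$, the pair $(s,\sigma)$ is replaced by another pair in its subshell. Equipartitioning is the uniform choice of the new pair. The flow of DRT corresponds to taking $N\to\infty$, then $\zeta\to0$, then $\rho\to0$. The replica method is a means of evaluating the subshell averages in this flow.

**Theorem 2.** *Fix $k\ge2$, $\rho\in(0,t_*]$ and $\zeta\ge0$. Start the DRT process and the true dynamics from any common configuration. Use any non-anticipating replacement rule, in particular the uniform one. Let $f$ be $m(t_w+t)$, $r(t_w+t)$ or $c(t_w+t,t_w)=\langle s,\sigma\rangle$, with $t_w+t\le t_*$. Then*
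$$
\mathbb E\big|f^{\rm DRT}-\mathbb Ef^{\rm true}\big|\le\frac{K^k}{\sqrt{k!}}+K\frac\zeta\rho+o(1)\qquad(N\to\infty),\tag{14}
$$
*where $K$ does not depend on $k$, $\rho$ or $\zeta$.*

Only the first term survives in the DRT limit. As in Theorem 1, the starting configuration may itself have aged for an arbitrary time.

Write $\gamma_k$ for any bound of the form $K^k/\sqrt{k!}$. I use the following elementary fact. If $0\le q_0\le K$ and
$$
0\le q_k(t)\le K\int_0^tq_{k-1}(u)\,du+\gamma_k^2,\tag{15}
$$
then $q_k\le K^k\sum_j1/(j!\,(k-j)!)$, which is again of the form $\gamma_k^2$. By (9),
$$
\sup_t\|a^{k+1}(t)-a^k(t)\|\le\gamma_k.\tag{16}
$$

Equation (16) alone would give an error $\gamma_k$ for each replacement, and hence a total that diverges as $\rho\to0$. The next two subsections show that the error per step is in fact proportional to $\rho$.

### 4.2. Fluctuations of the order parameters

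**Lemma 5.** *Let $y[\sigma]$ be either $y^k[\sigma]$ or the solution of (5) and (6) for a fixed regular $b$. Let $\Delta_j$ denote the change caused by flipping $\sigma_j$. For every $\sigma$ and $\alpha$, the matrix $(\Delta_jy_i(\alpha))_{ij}$ has operator norm at most $K$, uniformly in $k$.*

*Proof.* By (9), $|\Delta_jx(t)|^2\le K+K\int_0^t|\Delta_ja|^2$. Induction in (12), or Gronwall's inequality for (6), shows that every column of each of these matrices has Euclidean norm at most $K$.

Let $E(\alpha)$ be the operator norm. Lemma 1 gives
$$
\Delta_jF_\omega(\sigma_i,y_i)=O(\delta_{ij})+\int\varphi(\alpha;\sigma_i,y_i)\,\Delta_jy_i(\alpha)\,\nu_\omega(d\alpha)+O(|\Delta_jy_i|_\omega^2).
$$
The first matrix has norm at most $K$. The second has norm at most $K|E|_\omega$, because $\varphi$ is bounded and does not depend on $j$. The third has absolute column sums at most $K$ and absolute row sums at most $K|E|_\omega^2$. By Schur's test its norm is also at most $K|E|_\omega$.

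Averaging over $i$ does not increase these norms. Lemma 2 therefore gives $E(x(t))^2\le K+K\int_0^tE(a(u))^2du$, and the same induction or Gronwall argument completes the proof. ∎

Let $\sigma'=\sigma(\rho)$ be obtained from $\sigma$ by the true dynamics. Row norms are bounded by the operator norm, so Lemma 3(ii) gives
$$
\operatorname{Var}\,y_i[\sigma'](\alpha)\le K\rho\qquad\text{for every }i\text{ and }\alpha.\tag{17}
$$

Now take two families $y,\tilde y$ of the kind in Lemma 5, and put $\Delta=y[\sigma']-\tilde y[\sigma']$. Measure its mean and its fluctuation by
$$
M(\alpha)=\|\mathbb E\Delta(\alpha)\|,\qquad V(\alpha)^2=\mathbb E\|\Delta(\alpha)-\mathbb E\Delta(\alpha)\|^2.
$$
At site $i$, the difference of the outputs is $\int\bar\varphi_i\Delta_i\,d\nu_\omega$, where $\bar\varphi_i$ is the average of $\varphi$ over the segment joining the two inputs.

Let $\varphi_i^0$ be the deterministic value obtained by replacing $\sigma_i'$ with $\sigma_i$ and both inputs with their means. Lemma 1, (17) and $\Pr[\sigma'_i\ne\sigma_i]\le\rho$ give $\mathbb E|\bar\varphi_i-\varphi^0_i|_\omega^2\le K\rho$. Consider the identities
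$$
\mathbb E[\bar\varphi_i\Delta_i]=\mathbb E\bar\varphi_i\,\mathbb E\Delta_i+\mathbb E[(\bar\varphi_i-\varphi_i^0)(\Delta_i-\mathbb E\Delta_i)],
$$
$$
\bar\varphi_i\Delta_i-\varphi_i^0\,\mathbb E\Delta_i=\bar\varphi_i(\Delta_i-\mathbb E\Delta_i)+(\bar\varphi_i-\varphi_i^0)\,\mathbb E\Delta_i.
$$
Integrate them against $\nu_\omega$, apply the Cauchy–Schwarz inequality, and average the squares over sites. The result is
$$
M(\omega)^2\le K\big(|M|_\omega^2+\rho|V|_\omega^2\big),\qquad V(\omega)^2\le K\big(|V|_\omega^2+\rho|M|_\omega^2\big).\tag{18}
$$

### 4.3. Error in one time step

Let $\mathcal O_t(y)$ be either $\langle v,x(t)\rangle$ with $\|v\|\le1$, or the expression in (7) for $r$ or $c$. For $c$, the subscript stands for both times, which are shifted together. The *forecast* of depth $k$ is $\Phi_t^k(\sigma)=\mathcal O_t(y^k[\sigma])$.

**Lemma 6.** *For fixed $k\ge1$, uniformly in $\sigma$, $v$ and $t+\rho\le t_*$,*
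$$
\mathbb E\big|\Phi_t^k(\sigma')-\Phi_{t+\rho}^k(\sigma)\big|\le\rho\gamma_k+o(1).
$$

*Proof. Step 1: an exact reference solution.* Put $b=a^k[\sigma]-Ax^k[\sigma]$. This path is regular, uniformly in $k$, and $\|b-\beta h\mathbf 1\|\le\gamma_k$ by (16). By construction, $y^k[\sigma]$ solves the dynamical TAP equations with external field $b$.

Let $\tilde y[\sigma']$ solve them from $\sigma'$ with the shifted field $b(\rho+\cdot)$, which does not depend on $\sigma'$. By Theorem 1, both solutions describe true dynamics. The first uses $b$ throughout. The second, averaged over $\sigma'$, uses $\beta h\mathbf 1$ on $[0,\rho]$ and $b$ afterwards. Lemma 3(iii) and (iv) therefore give
$$
\|\mathbb E\tilde x(t)-x^k[\sigma](t+\rho)\|+|\mathbb E\mathcal O_t(\tilde y)-\Phi_{t+\rho}^k(\sigma)|\le\rho\gamma_k+o(1).\tag{19}
$$

*Step 2: fluctuations.* Apply (18) to $y^j[\sigma']-\tilde y[\sigma']$ for $1\le j\le k$, and write $M_j,V_j$. These are TAP solutions whose external fields differ by at most $\gamma_j+\gamma_k\le K\gamma_j$. Thus (9) gives $\sup M_j\le\gamma_j$.

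The difference $a^{j+1}-\tilde a$ equals $A(x^j-\tilde x)$ plus a deterministic term. Lemma 2, applied to the second inequality in (18), yields
$$
V_{j+1}(a(t))^2\le K\int_0^tV_j(a(u))^2du+\rho\gamma_j^2.
$$
Also $V_1^2\le K\rho$ by (17). By (15) and Lemma 2,
$$
\sup_\alpha V_k(\alpha)\le\sqrt\rho\,\gamma_k.\tag{20}
$$

*Step 3: means.* Define $d_k(t)=\|\mathbb Ex^k[\sigma'](t)-x^k[\sigma](t+\rho)\|$, so that $d_0\le2\rho$. We have
$$
\mathbb E(a^k[\sigma']-\tilde a)(t)=A\big(\mathbb Ex^{k-1}[\sigma'](t)-x^{k-1}[\sigma](t+\rho)\big)+A\big(x^k[\sigma](t+\rho)-\mathbb E\tilde x(t)\big).
$$
By (19), $M_k(a(t))\le Kd_{k-1}(t)+\rho\gamma_k+o(1)$. Apply Lemma 2 to the first inequality in (18), using (20), and then use (19) once more. This gives
$$
d_k(t)^2\le K\int_0^td_{k-1}(u)^2du+\rho^2\gamma_k^2+o(1).
$$
The inequality holds at every depth. By (15) and Lemma 2,
$$
\sup_\alpha M_k(\alpha)\le\rho\gamma_k+o(1).\tag{21}
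$$

*Step 4: observables.* Each $\mathcal O_t$ is a sum of bounded linear and bilinear forms in $(x,C,R)$. Separating means from fluctuations and using (17) gives
$$
|\mathbb E\mathcal O_t(y^k[\sigma'])-\mathbb E\mathcal O_t(\tilde y)|\le K\sup M_k+K\sqrt\rho\,\sup V_k.
$$
With (19)–(21), this proves the lemma for the mean of $\Phi^k_t(\sigma')$.

Finally, Lemma 5 gives $\lambda(\Phi_t^k)\le KN^{-1/2}$. Indeed, a kernel has $\lambda\le KN^{-1/2}$ because its matrix has $N$ equal rows. The terms linear in $\Delta_jx$ are controlled by the operator norm, and the terms quadratic in $\Delta_jx$ are $O(1/N)$ for each $j$. So $\operatorname{Var}\Phi_t^k(\sigma')\le K/N$. ∎

### 4.4. Time evolution of the magnetization, energy and autocorrelation function

*Proof of Theorem 2.* Along the DRT process, follow the forecast of depth $k-1$ for the final value of $f$. For the autocorrelation, use the two-time expression in (7) before $t_w$, and $\langle s,x(\cdot)\rangle$ afterwards. The two agree at $t_w$, since $C(t,0)=0$ and $x(0)=\sigma=s$.

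At the final time the forecast equals $f^{\rm DRT}$. At time zero it differs from $\mathbb Ef^{\rm true}$ by at most $\gamma_{k-1}+o(1)$, by (9), (16) and Theorem 1.

Cut the time interval at $t_w$ and at the replacement times. By Lemma 6, the changes of the forecast during the pieces have total mean absolute value at most $t_*\gamma_{k-1}+o(1)$.

It remains to bound the change at a replacement. The system (5) does not involve the couplings and is equivariant under permutations of the sites. After matching the sites, (9) shows that $(x^{k-1},C^{k-1},R^{k-1})$ changes by at most $K\zeta$. The only term of the forecast that contains $W$ satisfies
$$
g\langle x^{k-1},Wx^{k-1}\rangle=\langle x^{k-1},a^k-\beta h\mathbf 1\rangle-\beta J_0\langle\mathbf 1,x^{k-1}\rangle^2+O(1/N),
$$
and $a^k$ is part of $\mathcal D_k$. So each of the at most $t_*/\rho$ replacements changes the forecast by at most $K\zeta+O(1/N)$. Adding the three contributions gives (14). ∎

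## 5. Summary and discussion

I have shown that the dynamical TAP equations (5) and (6) describe Glauber dynamics of the SK model from every configuration. The proof rests on two facts. Thermal fluctuations have bounded covariance, so they are insensitive to a change of the couplings of Hilbert–Schmidt norm $o(\sqrt N)$. A change of that size is enough to make the couplings typical for any one of exponentially many mean trajectories.

The same equations identify the quantities missing from the closure in [13]. With the order parameter $\mathcal D_k$, DRT reaches accuracy $\varepsilon$ at a depth of order $\log(1/\varepsilon)/\log\log(1/\varepsilon)$. The bound holds for every distribution inside the subshell. Thus the failure of equipartitioning found in [11] does not prevent convergence.

The results have definite limits. The waiting time before the window is arbitrary, but the window length is fixed as $N\to\infty$, and no rate in $N$ is given. Theorem 2 concerns the subshell averages themselves and does not assert that a replica-symmetric saddle point evaluates them correctly. Extending the window to times that grow with $N$, and extending the replacement argument to $p$-body interactions, remain open.

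## Appendix A. Single-site estimates

This appendix proves Lemma 1. Condition on the ring times $u_1<\dots<u_n\le t$, including the extra ring in the case of $\chi$. Use the variables $z_l=H(u_l)+U_l$, which determine the path $S$. Then $H(u_l)=h_l+g\eta(u_l)$, where
$$
h_l=a(u_l)+g^2\int_0^{u_l}R(u_l,v)[S(v)-x(v)]\,dv
$$
depends only on $z_1,\dots,z_{l-1}$. Each output in (4) is the average over ring times of
$$
\int dz\;\phi(z)\;\mathbb E_\eta\prod_l\psi\big(z_l-h_l-g\eta(u_l)\big),\qquad|\phi|\le1.\tag{A.1}
$$
For $\chi$, one factor $\psi$ is replaced by $-\psi'$.

The product of the densities integrates to one, and $|\psi^{(j)}|\le K\psi$ for $j\le5$. By Gaussian interpolation, a derivative in $C(u_l,u_{l'})$ acts as a second derivative in $h_l,h_{l'}$. Along a segment, (A.1) therefore changes at a rate that is linear in the variations and bounded by
$$
KX(\Delta),\qquad X(\Delta)=\sum_l\sup_z|\Delta h_l|+\sum_{l,l'}|\Delta C(u_l,u_{l'})|.\tag{A.2}
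$$
For variations of the input,
$$
|\Delta h_l|\le|\Delta a(u_l)|+K\int_0^{u_l}\big(|\Delta R(u_l,v)|+|\Delta x(v)|\big)dv.
$$
Mecke's formula for the Poisson process turns the sums over rings into integrals against $\pi$. This gives the stated representation, with $|\varphi|\le K$.

The representation defines a linear form on all bounded $\Delta$. Its derivative along a segment with direction $\Delta'$ is bounded by the ring average of
$$
KX(\Delta)X(\Delta')+K\sum_l\int_0^{u_l}\big(|\Delta R(u_l,v)\,\Delta'x(v)|+|\Delta'R(u_l,v)\,\Delta x(v)|\big)dv.
$$
The number of rings has bounded moments. The Cauchy–Schwarz inequality and Mecke's formula thus bound this average by $K|\Delta|_\omega|\Delta'|_\omega$. Duality in $L^2(\nu_\omega)$ gives the Lipschitz bound for $\varphi$. The product rule extends both properties to $\Gamma-\mu\mu$. ∎

## Appendix B. Data independent of the couplings

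This appendix proves Lemma 4 by time discretization and state evolution, a route used in [5, 20]. I use the following published result [21]. It is Proposition 2.1 of [22], with vector-valued side information as in [21].

*State evolution.* Let $\mathsf G$ be a GOE matrix with off-diagonal variance $1/N$. Let $\xi_i\in\mathbb R^d$ be independent of $\mathsf G$, with an empirical law that converges together with its second moment. Let $f_k(\eta^0,\dots,\eta^{k-1};\xi)$ be Lipschitz functions, applied sitewise, and set
$$
\eta^k=\mathsf Gf_k-\sum_{j<k}\hat R_{kj}f_j,\qquad\hat R_{kj}=\operatorname{Av}\frac{\partial f_k}{\partial\eta^j}.\tag{B.1}
$$
Then site averages of pseudo-Lipschitz functions of $(\eta^0,\dots,\eta^k;\xi)$ converge in probability to their expectations under a limiting law. In that law the $\eta^k$ are centred, jointly Gaussian and independent of $\xi$, with $\mathbb E\eta^k\eta^j=\mathbb Ef_kf_j$.

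*Step 1: a discrete single-site model.* Let $t_k=k\delta$. Replace $\operatorname{sgn}$ by a smooth function with values in $[-1,1]$ that agrees with it outside $[-\delta,\delta]$. Let $a^\delta$ be $a$ cut off at $\pm\delta^{-2}$. At grid times the cutoff affects a fraction at most $K\delta^3$ of the sites.

On $(t_k,t_{k+1}]$ use the field
$$
H^k=a^\delta(t_k)+g\eta^k+g\sum_{j<k}R_{kj}f_j,\qquad f_j=S(t_j)-x(t_j),\tag{B.2}
$$
where $\mathbb E\eta^k\eta^j=C^\delta(t_k,t_j)$ and $R_{kj}=g\int_{t_j}^{t_{j+1}}R^\delta(t_k,u)\,du$. Define $C^\delta$ and $R^\delta$ by (4) and (10) for this process. This is an explicit forward recursion. The kernels are bounded and Lipschitz in $t$, uniformly in $\delta$. Differentiating (A.1) shows that $R_{kj}=\operatorname{Av}\mathbb E\,\partial f_k/\partial\eta^j$.

These kernels solve the continuous system (10) with residual $K\delta$, for the following reasons.

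- Restoring $\operatorname{sgn}$ changes the path only if some $|z_l|\le\delta$. This has probability at most $K\delta$.
- Restoring continuous time changes the covariances by at most $K\delta$. For $u_l\in(t_k,t_{k+1}]$, it changes $h_l$ by at most $|a(u_l)-a(t_k)|+K\delta(1+n)$. The bound (A.2) and the regularity of $a$ then apply.
- The sites affected by the cutoff contribute at most $K\delta$, since the outputs are bounded.

By stability, the kernels and the site outputs of the two models differ by at most $K\delta$, the latter in $\|\cdot\|$.

*Step 2: realization with $W'$.* Take any sequence of data, vectors $v$ and times, and fix $\delta$. Pass to a subsequence on which the times stay in fixed grid intervals and the empirical law of the bounded vectors $(\sigma_i,v_i,(a_i^\delta(t_k),x_i(t_k))_k)$ converges. By induction on $k$, the coefficients in (B.2) converge as well.

Let $\xi_i$ consist of this vector together with, for each grid interval, the indicator that clock $i$ rings and the threshold of its last ring. With the limiting coefficients, (B.2) defines bounded smooth functions $f_k$ with bounded derivatives. Run (B.1) with $\mathsf G$ equal to $W'$ plus an independent Gaussian diagonal. The operator norm of that diagonal tends to zero.

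State evolution gives $\hat R_{kj}\to R_{kj}$. Hence $\|H^k-a^\delta(t_k)-gW'f_k\|\to0$ in probability. It also shows that $\langle v,S(t_k)\rangle$ and $\langle S(t_k),S(t_j)\rangle$ converge to their values in the discrete single-site model. By Gaussian integration by parts,
$$
\langle f_k,W'f_k\rangle\to\mathbb E[f_k\eta^k]+\sum_{j<k}R_{kj}\,\mathbb E[f_kf_j]=2\sum_{j<k}R_{kj}\,C^\delta(t_k,t_j).
$$
By step 1, the last sum is $2g\int_0^{t_k}R(t_k,u)C(t_k,u)\,du+O(\delta)$.

*Step 3: comparison with Glauber dynamics.* Using the same rings and thresholds, let $\hat\sigma_i$ be reset to $\operatorname{sgn}(H_i^k+U)$. This is an Ising process driven by the non-anticipating field $H^k$.

For $t\in(t_k,t_{k+1}]$, the spin $\hat\sigma_i(t)$ differs from $S_i(t_k)$ only if the clock rings in between or some earlier $|z_l|\le\delta$. Thus $\mathbb E\|\hat\sigma(t)-S(t_k)\|^2\le K\delta$. On the event $\|W'\|_{\rm op}\le3$, the field error
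$$
e(t)=H^k-a(t)-gW'(\hat\sigma(t^-)-x(t))
$$
therefore satisfies $\mathbb E\|\bar e(t)\|\le K\sqrt\delta+o(1)$, in probability over $W'$.

By Lemma 3(iii) and (iv), the three expectations in Lemma 4 differ from those for $\hat\sigma$ by at most $K\sqrt\delta+o(1)$. Those for $\hat\sigma$ differ from the limits in step 2 by the same amount, since the observables are bounded and Lipschitz on this event. The sequence and $\delta$ were arbitrary, so Lemma 4 follows. ∎
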